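\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\title{A Subdivision Algorithm for All Real Zeros\\ at the Square Root of the B\'ezout Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Bez}{\mathcal{B}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\begin{document}
\maketitle

\begin{abstract}
A random (Kostlan) system of $n$ real polynomial equations with $\Bez$ complex zeros has on average only $\sqrt{\Bez}$ real zeros. We show that all of the real zeros can be found without paying for the complex ones. For every $\varepsilon>0$ we give a deterministic subdivision algorithm whose average cost is $\Bez^{1/2+\varepsilon}$ times a polynomial in the input size, for any number of equations and any degrees. The exponent $1/2$ is optimal. For $n$ quadrics the cost is $O(2^{(1/2+\varepsilon)n})$, whereas there are $2^n$ complex zeros. The algorithm never errs: on every system whose real zeros are nonsingular, it returns exactly one certified starting point for Newton's method per real zero. It skips the coarse levels of the subdivision by tracing the set where the residual is small, after certifying that this set is connected.
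\end{abstract}

\section{Introduction}

Intersecting curves and surfaces, finding the configurations of a mechanism, and computing the operating points of a power network all lead to one task: list the real solutions of $n$ polynomial equations in $n$ unknowns. If the degrees are $d_1,\ldots,d_n$, a generic system has $\Bez=d_1\cdots d_n$ complex zeros. Usually few of them are real. Shub and Smale \cite{shubsmale} proved that under the standard Gaussian model, the Kostlan distribution, the expected number of real zeros is exactly $\sqrt{\Bez}$. This article asks whether the real zeros can be found at a cost comparable to their own number. We write $D$ for the largest degree and $N$ for the number of coefficients.

Algebraic methods \cite{gls,hoeven} first compute a representation of all complex zeros, so they cost at least $\Bez$. Homotopy methods find one zero of a random complex system in average polynomial time \cite{beltran,lairez}, but a complete list of real zeros is obtained from them by following $\Bez$ paths. Continuation methods that follow only real paths were designed by Bates and Sottile \cite{bates} for systems with few monomials, and by Erg\"ur and de Wolff \cite{ergur} for systems whose coefficients satisfy certain concavity conditions.

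Subdivision methods \cite{toth,sherbrooke} work in real space from the start. Our point of departure is the Kantorovich-Test Subdivision algorithm (KTS) of Srijuntongsiri and Vavasis \cite{sv}. It discards a patch when a convex set bounding the function values misses the origin, and it certifies zeros by Kantorovich's theorem. Their analysis, for two equations, uses a condition number that involves all complex zeros, and they ask for a tighter bound. Cucker, Krick, Malajovich and Wschebor \cite{ckmw1,ckmw3} treat any $n$ with a grid method of cost $(nD\kappa)^{O(n)}$, where $\kappa$ is a real condition number. For $n=1$, Emiris, Galligo and Tsigaridas \cite{emiris} show that bisection profits from the scarcity of real zeros. The difficulty for large $n$ is that the whole gain, which is $2^{n/2}$ for quadrics, is erased by the loss of a modest constant factor per dimension.

A different idea is to move from one zero to the next along curves on which all but one of the equations hold, possibly after a linear change of equations \cite{branin,mathorp}. Such methods can miss zeros because the curves need not be connected \cite{molzahn}. Finally, Montanari and Subag \cite{ms} study the problem of finding a single real zero of a Kostlan system. With high probability, their Hessian descent succeeds in polynomial time when the unknowns outnumber the equations by about $\sqrt{n\log n}$. Their search for square systems costs roughly $N(CD\sqrt{n\log D})^n$. We know of no earlier algorithm that was shown to find all real zeros of $n$ random quadrics in time $O(c^n)$ with $c<2$.

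The algorithm of this article combines subdivision with tracing. It finds and certifies all real zeros of every system that has no singular real zero (Theorem \ref{thm:correct}). For each $\varepsilon>0$, its average cost on Kostlan systems is at most
\[
C_\varepsilon\,D^{C}N\,\Bez^{1/2+\varepsilon},
\]
where $C$ is an absolute constant (Theorem \ref{thm:main}). Writing down the answer already takes $\sqrt{\Bez}$ steps on average, so the exponent cannot be improved. If the list is allowed to be incomplete with probability $e^{-n}$, the cost is at most $N\sqrt{\Bez}\exp(C\sqrt n\log^{3/2}(nD))$ (Theorem \ref{thm:fast}).

The proof has three parts. First, when the image of a small box is bounded by a zonotope, the expected number of boxes that cannot be excluded is close to $\sqrt{\Bez}$ on every sufficiently fine grid. Second, these boxes can be reached without visiting any coarser grid, because the set where the residual is small is connected. Third, and this is what makes the list provably complete, connectedness can be certified for the given input in far less time than it takes to cover the domain.

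Several ingredients have antecedents. Tracing a set through adjacent cells goes back to Allgower and Schmidt \cite{allgower}; see also \cite{boissonnat}. The average cost of an adaptive subdivision is bounded through local probabilities in \cite{cet}. That the squared residual has a direction of negative curvature is the idea behind the Hessian descent of \cite{ms}. We use that descent to find a first point, and we use two such directions to obtain connectedness. Kent-Dobias \cite{kent} studies the topology of related solution sets by methods of statistical physics.

\section{The theorem of Kantorovich}

We write $|\cdot|$ for the Euclidean norm, $\norm{\cdot}$ for the operator norm of a linear or multilinear map, and $\norm{\cdot}_F$ for the Frobenius norm. We need the following case of Kantorovich's theorem in affine invariant form.

\begin{thm}[see \cite{deuflhard,sv}]\label{thm:kant}
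Let $\omega>0$, and let $g$ be a differentiable map from the ball $\{|y|<1/\omega\}\subset\R^n$ to $\R^n$ with $g'(0)$ invertible. Suppose that
\[
\norm{g'(0)^{-1}(g'(y)-g'(z))}\le\omega|y-z|
\]
on this ball and that $\omega\,|g'(0)^{-1}g(0)|\le1/4$. Then $g$ has exactly one zero $y^*$ in the ball, and the Newton iterates $y^t$ from $y^0=0$ satisfy $|y^t-y^*|\le2^{-2^t}/\omega$ for all $t\ge0$.
\end{thm}

Our systems are homogeneous, and their zeros are sought on the unit sphere $S^n\subset\R^{n+1}$. For $p\in S^n$, let the columns of $U$ be an orthonormal basis of $p^\perp$. Adapting a term of \cite{sv}, we call $p$ a \emph{fast starting point} for $f$ if Theorem \ref{thm:kant} applies to $g(y)=f(p+Uy)$. Its \emph{associated zero} is $(p+Uy^*)/|p+Uy^*|$.

\section{Formulation and representation of the problem}

Put $\nu=n+1$. Let $f=(f_1,\ldots,f_n)$ consist of real forms in $\nu$ variables, of degrees $2\le d_1\le\cdots\le d_n=D$. Linear equations can be eliminated beforehand. Thus $\Bez\ge2^n$ and $N=\sum_i\binom{n+d_i}{n}$. A zero on $S^n$ is \emph{nonsingular} if the derivative of $f$ on the tangent space is invertible. The problem is to return one fast starting point for each zero on $S^n$. The real projective zeros are the antipodal pairs of these. Cost means the number of arithmetic operations, square roots and comparisons of real numbers, with random access to memory.

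A \emph{Kostlan system} is
\[
f_i(x)=d_i^{-1/2}\sum_{|\alpha|=d_i}\binom{d_i}{\alpha}^{1/2}\xi_{i\alpha}x^\alpha ,
\]
with independent standard normal $\xi_{i\alpha}$. The factor $d_i^{-1/2}$ is a convenience that does not change the zeros. Since $\E f_i(x)f_i(x')=\langle x,x'\rangle^{d_i}/d_i$, the distribution is invariant under rotations. Almost surely all zeros are nonsingular.

For fixed $p$ and $U$, expand
\begin{equation}\label{eq:expand}
g(y)=f(p+Uy)=g_0+g_1y+\sum_{j\ge2}g_j(y,\ldots,y),
\end{equation}
where $g_j$ is a symmetric $j$-linear map. We identify such maps with vectors of forms. For a Kostlan system, rotating $p$ to a coordinate vector shows the following.
\begin{enumerate}
\item All components of $g_0,g_1,g_2,\ldots$ are independent centered Gaussian forms. The $i$th component of $g_j$ has covariance $d_i^{-1}\binom{d_i}{j}\langle y,y'\rangle^j$.
\item In particular, the $i$th entry of $g_0$ has variance $1/d_i$, and $g_1$ has independent standard normal entries.
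\item The $i$th entry of $g_j(v_1,\ldots,v_j)$ has variance at most $d_i^{j-1}\prod_a|v_a|^2/j!$.
\end{enumerate}

Fix $0<s_0<1$. The \emph{patches of level $0$} are the closed cubes of the grid $(s_0/\sqrt\nu)\mathbb{Z}^\nu$ that meet $S^n$. A patch of level $\ell$ is bisected in coordinate $\ell\bmod\nu$, and the halves that meet $S^n$ are patches of level $\ell+1$. The \emph{size} of a patch of level $\ell$ is
\[
s_\ell=s_0\,2^{-\lfloor\ell/\nu\rfloor}.
\]
Its diameter is at most $s_\ell$, and its sides are at least $s_\ell/(2\sqrt\nu)$. Each patch $X$ has a \emph{base point} $p\in X\cap S^n$, chosen on a segment joining points of $X$ of least and greatest norm. It also has a basis $U$, obtained from $n$ plane rotations that take a coordinate vector to $p$. Neither depends on $f$. Applying the rotations to $f$ yields (\ref{eq:expand}) in $(nD)^{O(1)}N$ operations.

The volume $\kappa_i$ of the unit ball $B^i\subset\R^i$ satisfies
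\begin{equation}\label{eq:kappa}
\kappa_i\le(2\pi)^{i/2}/\sqrt{i!}\le(2\pi e/i)^{i/2}.
\end{equation}
All patches lie in $2B^\nu$. Hence there are at most $2^\ell(9/s_0)^\nu$ patches of level $\ell$.

\section{The Trace-and-Subdivide algorithm}

The algorithm has a parameter $0<\theta\le1/20$. At level $\ell$ it uses only the first $m_\ell$ equations to exclude patches. We always require
\begin{equation}\label{eq:admissible}
s_0\le\theta,\qquad d_is_\ell^2\le\theta^6\ \text{ for } i\le m_\ell,\qquad m_\ell=n\ \text{ for large }\ell.
\end{equation}
Except in Theorem \ref{thm:fast}, the choice is
\begin{equation}\label{eq:default}
D_0=\left\lceil(9/\theta^4)^{1/\theta}\right\rceil,\qquad s_0=\theta^3/\sqrt{D_0},\qquad m_\ell=\#\{i:d_is_\ell^2\le\theta^6\}.
\end{equation}
The equations used at level $0$ are then those of degree at most $D_0$. The letters $C,c$ denote positive absolute constants, and $C_\theta,c_\theta$ denote positive constants depending only on $\theta$.

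The algorithm uses three tests. Two of them involve a computable upper bound $[T]\ge\norm{T}$ for a symmetric multilinear map $T$, which is defined in Section \ref{sec:norm}.

The first is the \emph{exclusion test}. Let $X$ be a patch of level $\ell$ and size $s$, and let $g$ be the expansion (\ref{eq:expand}) of the first $m_\ell$ equations at its base point. Put
\begin{equation}\label{eq:rho}
Y=(1+s^2)\,U^T(X-p),\qquad
\rho=\theta^2s\left(\sqrt n+\frac{\norm{g_1}_F}{\sqrt n}\right)+\sum_{j\ge2}[g_j](2s)^j.
\end{equation}
Note that $|y|\le2s$ on $Y$. Let $\Delta$ be the distance from the origin to the zonotope $g_0+g_1Y$. The test computes $\hat\Delta$ with $\Delta\le\hat\Delta\le\Delta+\rho$. The patch is \emph{excluded} if $\hat\Delta>2\rho$, and it \emph{survives} otherwise. If $m_\ell=0$, every patch survives.

The second is the \emph{Kantorovich test}. Here $g$ is the expansion of all $n$ equations. Put
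\[
\mu=\norm{g_1^{-1}}_F,\qquad \beta=\sum_{j\ge2}j^2\norm{g_j}_F(nD)^{2-j},\qquad \omega=\mu\beta+nD.
\]
The patch passes if $g_1$ is invertible and $\omega\max\{|g_1^{-1}g_0|,2s\}\le1/4$. Since $\beta$ bounds $\norm{g''}$ on the ball of radius $1/(nD)\ge1/\omega$, the base point of such a patch is a fast starting point.

The third is the \emph{connectivity test}, which is performed only once. Put
\[
F=(f_1,\ldots,f_{m_0}),\qquad \delta=\theta^2s_0/2,\qquad \Omega=\{x\in S^n:|F(x)|\le\delta\sqrt n\}.
\]
The test uses constants $K\ge1$, $L\in\mathbb{N}$, $\tau>0$, $\Lambda=D_0^8K^2$ and $n_0>2\Lambda/\tau$. They depend only on $\theta$ and are fixed in the proof of Theorem \ref{thm:pass}. Define the polynomial matrices
\[
\Pi=I-xx^T,\qquad W=\frac1n\Pi F'(x)^TF'(x)\Pi,\qquad A=\frac1n\sum_{i\le m_0}f_i(x)\,\Pi f_i''(x)\Pi
\]
and $P=\Pi(I-W/\Lambda)^L$, and the polynomial
\[
\Phi(x)=\frac1n\tr\big(P\,(W+A-\delta^2\Pi)\big).
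\]
The entries of $\Pi$, $W$ and $A$ are even in $x$. So $\Phi$ is even, of degree at most $J=(L+2)(2D_0+2)$. Let $e_0$ be the first coordinate vector. Multiplying the homogeneous parts of $\Phi-\Phi(e_0)$ by powers of $|x|^2$ gives a form $\Psi$ of degree $J$ that equals $\Phi-\Phi(e_0)$ on $S^n$. Let $F_{(d)}$ consist of the equations of $F$ of degree $d$. The system passes the test if $n\ge n_0$ and
\begin{align}
[F_{(d)}]&\le K\sqrt n\quad\text{for all } d\le D_0,\label{eq:testa}\\
\Phi(e_0)+[\Psi]&\le-\tau.\label{eq:testb}
\end{align}

\begin{flushleft}\textbf{Algorithm TS} (Trace and Subdivide):\end{flushleft}
\begin{enumerate}
\item Perform the connectivity test.
\begin{itemize}
\item If $f$ passes, find $x\in\Omega$ by the descent of Lemma \ref{lem:morse}. Run a breadth-first search from a patch of level $0$ that contains $x$. Apply the exclusion test to each patch reached. If it survives, continue to the patches of level $0$ that share a facet with it.
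\item If $f$ fails, apply the exclusion test to all patches of level $0$.
\end{itemize}
Put the surviving patches in a queue.
\item While the queue is not empty, remove its first patch $X$.
\begin{itemize}
\item If $X$ passes the Kantorovich test, accept $X$.
\item Otherwise bisect $X$, apply the exclusion test to the halves that are patches, and append the survivors to the queue.
\end{itemize}
\item Group the accepted patches by their associated zeros, and output one base point from each group.
\end{enumerate}

Step 2 follows the pattern of KTS. There are three main differences, and each avoids a loss that is exponential in $n$.
\begin{itemize}
\item A patch is cut into two pieces instead of $2^\nu$. Likewise, the search visits $2\nu$ neighbors of a cube instead of $3^\nu-1$.
\item The linear part of $g$ is bounded by the exact image of a box. Replacing a cube by its circumscribed ball would multiply volumes by about $(\pi e/2)^{n/2}>2^n$.
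\item Subdivision starts from a fine grid, of which normally only a small part is ever seen.
\end{itemize}

\section{Implementation details}

\subsection{Bounding the norm of a form}\label{sec:norm}

A net on the whole sphere is too large for our budget. We use nets on small blocks of coordinates instead. Such exchanges of accuracy for time are familiar in polynomial optimization \cite{barvinok,bhatti}.

Let $T$ be a symmetric $j$-linear map on $\R^q$, where $q\le\nu$, with at most $n$ components. Define an integer $b$ and a finite set $\mathcal X$ as follows.
\begin{itemize}
\item If $j\ge\theta q$, let $b=q$, and let $\mathcal X$ consist of the coordinate vectors.
\item Otherwise let $b=\lceil j/\theta\rceil\le q$, and split the coordinates into $b$ blocks of size at most $w=\lceil q/b\rceil$. Let $\mathcal X$ consist of the vectors in $w^{-1/2}\mathbb{Z}^q$ that have norm at most $2$ and are supported on one block.
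\end{itemize}
In both cases $b\le2j/\theta$. Set
\[
[T]=b^{j/2}\max_{v_1,\ldots,v_j\in\mathcal X}|T(v_1,\ldots,v_j)|,\qquad M_\theta=(1400/\theta)^{\theta\nu}\le2^\nu.
\]

\begin{lemma}\label{lem:norm}
\begin{enumerate}
\item[(a)] $\norm{T}\le[T]$.
\item[(b)] The maximum involves at most $2^{\nu+j}$ unordered tuples. It can be computed with $(\nu j)^{O(1)}M_\theta$ operations per coefficient of $T$.
\item[(c)] Suppose that $T$ has independent centered Gaussian components, and that each entry of $T(v_1,\ldots,v_j)$ has variance at most $\sigma^2\prod_a|v_a|^2/j!$. Then $\norm{[T]}_{L^{2n}}\le4\sigma\sqrt n\,(16e/\theta)^{j/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) In the first case regard each coordinate as a block. The unit ball of a block lies in the convex hull of $\pm\mathcal X$; in the second case this holds because a cell of the grid in the block has diameter at most $1$. The norms of the $b$ blocks of a unit vector sum to at most $\sqrt b$. So $B^q\subseteq\sqrt b\,\mathrm{conv}(\pm\mathcal X)$, and (a) follows by multilinearity.

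(b) In the first case there are $\binom{q+j-1}{j}\le2^{\nu+j}$ tuples, and the values of $T$ on them are its coefficients divided by multinomial coefficients. In the second case, comparing volumes by (\ref{eq:kappa}) gives $|\mathcal X|\le b\,11^w$. Since $wj\le2\theta q$ and $j<\theta q$, the number of unordered tuples is at most
\[
\big(e(|\mathcal X|+j)/j\big)^j\le(4e/\theta)^j\,11^{wj}\le M_\theta .
\]
Each value is obtained by taking $j$ directional derivatives.

(c) We have $\norm{\chi_n}_{L^{2n}}\le\sqrt{3n}$. So each $|T(v_1,\ldots,v_j)|$ has $L^{2n}$ norm at most $\sigma2^j\sqrt{3n/j!}$. Taking the maximum costs a factor $2^{(\nu+j)/(2n)}\le2^{1+j/2}$. Finally, $b^j/j!\le(2e/\theta)^j$.
\end{proof}

\subsection{Distance to the zonotope}

The number $\Delta^2$ is the minimum of the convex function $|g_0+g_1U^Tz|^2$ on the box $(1+s^2)(X-p)$. The box has diameter at most $2s$, and the gradient has Lipschitz constant at most $2\norm{g_1}_F^2$. After $t$ steps, the projected gradient method has error at most $4s^2\norm{g_1}_F^2/t$ \cite[Chapter 10]{beck}. For $t=\lceil4n/\theta^4\rceil$ this is at most $\rho^2$. The square root of the value reached serves as $\hat\Delta$.

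\subsection{Removal of duplicates}\label{sec:dup}

Suppose that a patch of size $s$ is accepted. Its associated zero is at angle at most $\arctan(1/(2\omega))$ from $p$, and every other zero is at angle at least $\arctan(1/\omega)$. The difference is at least $1/(4\omega)\ge2s$. So the associated zero is at Euclidean distance more than $s$ from every other zero.

Let $R$ be the number of patches examined, and let $s_*$ be the least size of an accepted patch. Use Newton's method to compute each associated zero to within $\sigma=s_*/(4R\nu)$. Sort these points by their first coordinate, and cut the list at each gap larger than $2\sigma$. Treat each part in the same way with the second coordinate, and so on. Two approximations of one zero are never separated. In a final group each coordinate varies by at most $2\sigma(R-1)$, so the corresponding zeros are within $2\sigma R\sqrt\nu<s_*$ of one another and coincide. This carries out Step 3.

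\begin{lemma}\label{lem:cost}
Let $R_\ell$ be the number of patches of level $\ell$ that are examined. Apart from the connectivity test and the descent, the cost of TS is at most
\[
(nD/\theta)^C\,M_\theta\,N\log(9/s_0)\sum_{\ell\ge0}(\ell+1)R_\ell .
\]
\end{lemma}

\begin{proof}
The two tests on one patch cost $(nD/\theta)^CM_\theta N$. The search keeps the visited cubes in a balanced tree. This and the sorting cost $\nu^CR\log(2R)$. No level exceeds $R$, so $s_*\ge s_02^{-R}$, and Step 3 takes $O(\log(R\nu/s_0))$ Newton steps per accepted patch.

It remains to bound $R\log R\le R+\sum_{i\le R}\log i$. List the examined patches by level. If the $i$th has level $\ell$, then $i\le2^{\ell+1}(9/s_0)^\nu$, so $\log i\le2\nu(\ell+1)\log(9/s_0)$.
\end{proof}

\section{Significance of the connectivity test}

This section shows that the search in Step 1 cannot miss a zero. No randomness is involved. We begin with the patches that must survive.

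\begin{lemma}\label{lem:survive}
Let $X$ be a patch of level $\ell$ and size $s$. If some $x\in X\cap S^n$ satisfies $|(f_1,\ldots,f_{m_\ell})(x)|\le\theta^2s\sqrt n/2$, then $X$ survives.
\end{lemma}

\begin{proof}
Let $\lambda=\langle x,p\rangle\ge1-s^2/2$. Then $x/\lambda=p+Uy$ with $y=U^T(x-p)/\lambda$. The set $X-p$ is convex and contains $0$, and $1/\lambda\le1+s^2$. Hence $y\in Y$. By (\ref{eq:admissible}), $\lambda^{d_i}\ge1/2$ for $i\le m_\ell$, so $|g(y)|\le\theta^2s\sqrt n$. Lemma \ref{lem:norm}(a) now gives $|g_0+g_1y|\le\rho$. Therefore $\Delta\le\rho$ and $\hat\Delta\le2\rho$.
\end{proof}

Consider $H=|F|^2/(2n)$ on $S^n$, so that $\Omega=\{H\le\delta^2/2\}$. Differentiate twice along a great circle and use Euler's identity. For a unit vector $v\perp x$, this gives
\begin{equation}\label{eq:hess}
n\Hess H(x)(v,v)=|F'(x)v|^2+\langle F(x),F''(x)(v,v)\rangle-\sum_{i\le m_0}d_if_i(x)^2 .
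\end{equation}
For $0<\gamma\le1\le\Gamma$, we say that $F$ has the \emph{$(\gamma,\Gamma)$ saddle property} if
\begin{enumerate}
\item[(i)] at every point outside $\Omega$, the Hessian of $H$ has at least two eigenvalues less than $-\gamma$;
\item[(ii)] $H$ and its third derivatives along great circles of unit speed are at most $\Gamma$ in absolute value.
\end{enumerate}
By the chain rule, (ii) holds with $\Gamma=11a^2$ if $F$ and its first three derivatives have norm at most $a\sqrt n$ on $S^n$.

\begin{lemma}\label{lem:morse}
If $F$ has the $(\gamma,\Gamma)$ saddle property, then $\Omega$ is nonempty and connected. A point of $\Omega$ can be found in at most $12(\Gamma/\gamma)^3$ descent steps, each of cost $(nD)^{O(1)}N$.
\end{lemma}

\begin{proof}
Start at $e_0$. At a point $x\notin\Omega$, diagonalize the quadratic form $\Hess H+\gamma I$ by completing squares. This yields a unit vector $v\perp x$ with $\Hess H(v,v)<-\gamma$. Normalize the two vectors $x\pm(\gamma/\Gamma)v$, and move to the one with the smaller value of $H$. The angle $t$ of the step lies in $[\gamma/(2\Gamma),\gamma/\Gamma]$. So $H$ decreases by at least $\gamma t^2/2-\Gamma t^3/6\ge\gamma^3/(12\Gamma^2)$. Since $0\le H\le\Gamma$, we reach $\Omega$ within the stated number of steps.

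Let $a>\delta^2/2$ be a regular value of $H$. A perturbation that is small in $C^2$ and supported in $\{H>a\}$ makes all critical points in that set nondegenerate, and leaves $\{H\le a\}$ unchanged. By (i) these critical points have index at least two. By Morse theory \cite[\S3]{milnor}, $S^n$ is obtained from $\{H\le a\}$, up to homotopy, by attaching cells of dimension at least two. Attaching such cells does not change the number of components, so $\{H\le a\}$ is connected. Let $a$ decrease to $\delta^2/2$. Then $\Omega$ is a decreasing intersection of compact connected sets, and hence is connected.
\end{proof}

\begin{lemma}\label{lem:sound}
If $f$ passes the connectivity test, then $F$ has the $(\delta^2,11\Lambda)$ saddle property.
\end{lemma}

\begin{proof}
By (\ref{eq:testa}), $F$ and its first three derivatives have norm at most $D_0^4K\sqrt n=\sqrt{\Lambda n}$ on $S^n$. This gives (ii). It also gives $\norm W\le\Lambda$, $\norm A\le\Lambda$ and $0\preceq P\preceq I$ at every $x\in S^n$.

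Let $G=W+A-\delta^2I$, acting on $x^\perp$. Its eigenvalues are at least $-2\Lambda$. If at most one of them were negative, we would have $n\Phi(x)=\tr(PG)\ge-2\Lambda>-\tau n$. But (\ref{eq:testb}) gives $\Phi(x)\le\Phi(e_0)+\norm\Psi\le-\tau$. So $G$ has two negative eigenvalues. Outside $\Omega$, the last sum in (\ref{eq:hess}) exceeds $2\delta^2n$. Hence $\Hess H\preceq G-\delta^2I$ there, which gives (i).
\end{proof}

\begin{thm}\label{thm:correct}
Let $f$ be any system whose zeros on $S^n$ are nonsingular. Then TS halts and outputs exactly one fast starting point for each zero.
\end{thm}

\begin{proof}
For fixed $f$ we have $\rho=O(s)$ and $\beta=O(1)$, uniformly over the patches. At large levels $m_\ell=n$, so a surviving patch has $|f(p)|=O(s)$. By compactness $p$ is then close to a zero, and $\mu=O(1)$. Hence all surviving patches of large level pass the Kantorovich test, and TS halts.

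By Lemma \ref{lem:survive}, every patch of level $0$ that meets $\Omega$ survives. We claim that Step 1 reaches all of these patches. This is clear if the connectivity test fails. Otherwise $\Omega$ is connected by Lemmas \ref{lem:morse} and \ref{lem:sound}. Any two of the patches are then joined by a chain in which consecutive patches share a point of $\Omega$. The cubes of the grid that contain a given point are connected to one another through common facets, which proves the claim.

Every zero $\zeta$ lies in $\Omega$, and a patch that contains $\zeta$ is never excluded. So $\zeta$ lies in an accepted patch. In the chart of that patch, $\zeta$ corresponds to a point $y\in Y$ with $|y|\le2s<1/\omega$. By uniqueness, $\zeta$ is the associated zero. Section \ref{sec:dup} shows that it is reported once.
\end{proof}

\section{Time complexity analysis}

From now on $f$ is a Kostlan system. We count the surviving patches, show that small survivors rarely fail the Kantorovich test, and show that the connectivity test rarely fails.

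\begin{lemma}\label{lem:rho}
Under (\ref{eq:admissible}), the radius $\rho$ of a patch of size $s$ satisfies $\norm{\rho}_{L^{2n}}\le C\theta^2s\sqrt n$.
\end{lemma}

\begin{proof}
The $L^{2n}$ norm of $\norm{g_1}_F$ is at most $\sqrt{n^2+2n}$, which handles the first term of $\rho$. Lemma \ref{lem:norm}(c) applies to $g_j$ with $\sigma=(\theta^3/s)^{j-1}$. So the sum in (\ref{eq:rho}) has $L^{2n}$ norm at most
\[
4s\sqrt n\sum_{j\ge2}(64e/\theta)^{j/2}\theta^{3(j-1)}.
\]
This geometric series has first term $64e\theta^2$ and ratio less than $1/2$.
\end{proof}

The next estimate is the source of the square root. It counts all patches of a level, whether or not the algorithm reaches them.

\begin{thm}\label{thm:count}
Assume (\ref{eq:admissible}), and put $s=s_\ell$ and $m=m_\ell$. For each patch $X$ of level $\ell$, let $E_X$ be an event of probability at most $\varpi$ that depends only on the terms $g_j$, $j\ge1$, of the expansion of $f$ at the base point of $X$. The expected number of patches of level $\ell$ that survive and for which $E_X$ occurs is at most
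\[
\frac{18\,\nu^{3/2}}{\theta}\,e^{C\theta n}\left(\frac{9}{\theta s}\right)^{n-m}\sqrt{d_1\cdots d_m}\;\varpi^{1/4}.
\]
\end{thm}

\begin{proof}
Let $g$ denote the expansion of the first $m$ equations. If $X$ survives, then $-g_0\in g_1Y+2\rho B^m$. The vector $g_0$ is independent of $g_1$, $\rho$ and $E_X$. Bounding its density by its maximum gives
\begin{equation}\label{eq:density}
\Pr(X\text{ survives},\,E_X)\le\frac{\sqrt{d_1\cdots d_m}}{(2\pi)^{m/2}}\;\E\big[\vol_m(g_1Y+2\rho B^m)\,1_{E_X}\big].
\end{equation}
Let $h_0,\ldots,h_n$ be the sides of $X$. For a set $S$ of coordinates, let $V_S$ be the $|S|$-dimensional volume of the parallelepiped spanned by the vectors $g_1U^Te_a$, $a\in S$. Steiner's formula for a zonotope \cite{schneider} reads
\[
\vol_m(g_1Y+2\rho B^m)=\sum_{i=0}^m\kappa_i(2\rho)^i(1+s^2)^{m-i}\sum_{|S|=m-i}V_S\prod_{a\in S}h_a .
\]

The vectors $U^Te_a$ have norm at most $1$. So for $|S|=m-i$, the variable $V_S$ is distributed as a constant in $[0,1]$ times a product of independent variables $\chi_{i+1},\ldots,\chi_m$. Hence
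\[
\E V_S^4\le\prod_{a=i+1}^ma(a+2)\le\nu^2(m!/i!)^2.
\]
H\"older's inequality with exponents $2,4,4$ and Lemma \ref{lem:rho} give
\[
\E\big[(2\rho)^iV_S1_{E_X}\big]\le(C\theta^2s\sqrt n)^i\sqrt{\nu\,m!/i!}\;\varpi^{1/4}.
\]

Put $k=\nu-m$. There are $\binom{\nu}{k+i}$ sets $S$ of size $m-i$, and for each of them $\prod_{a\in S}h_a\le\vol(X)(2\sqrt\nu/s)^{k+i}$. The patches have disjoint interiors and lie in the shell $1-s\le|x|\le1+s$. So their volumes sum to at most $2s\nu\kappa_\nu(1+s)^n$. Sum (\ref{eq:density}) over $X$ and use $s\le\theta$. The expected number is at most
\[
2s\nu^{3/2}e^{2\theta n}\sqrt{d_1\cdots d_m}\;\varpi^{1/4}\cdot Z_1Z_2,
\]
where
\[
Z_1=\frac{\kappa_\nu\sqrt{m!}}{(2\pi)^{m/2}}\left(\frac{2\sqrt\nu}{s}\right)^k,\qquad
Z_2=\sum_{i=0}^m\binom{\nu}{k+i}\frac{\kappa_i}{\sqrt{i!}}\,(C\theta^2\nu)^i .
\]
By (\ref{eq:kappa}) and $\nu!/m!\ge(\nu!)^{k/\nu}\ge(\nu/e)^k$,
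\[
Z_1\le(2\pi)^{k/2}\sqrt{m!/\nu!}\,(2\sqrt\nu/s)^k\le(9/s)^k.
\]
By (\ref{eq:kappa}) and $\binom\nu a\le(1+\theta)^\nu\theta^{-a}$,
\[
Z_2\le e^{\theta\nu}\theta^{-k}\sum_{i\ge0}\frac{(C\theta\nu)^i}{i!}\le\theta^{-k}e^{C\theta n}.
\]
Since $k=n-m+1$, the theorem follows.
\end{proof}

\begin{lemma}\label{lem:kfail}
Assume (\ref{eq:admissible}), and let $X$ be a patch of size $s$ at a level with $m_\ell=n$. There is an event $E_X$, depending only on the $g_j$ with $j\ge1$, such that $\Pr(E_X)\le C(nD)^2s^{1/4}$ and such that $E_X$ occurs whenever $X$ survives and fails the Kantorovich test.
\end{lemma}

\begin{proof}
Put $\Xi=2\norm{g_1}_F+2\rho/s$ and $t=s^{-1/4}/3$. Let $E_X$ be the event $\max\{\mu,\beta,\Xi,nD\}>t$, with $\mu=\infty$ if $g_1$ is singular. If $X$ survives, then $|g_0|\le s\Xi$. If moreover $E_X$ does not occur, then $t\ge2$, $\omega\le2t^2$ and $\max\{|g_1^{-1}g_0|,2s\}\le st^2$. Since $2st^4<1/4$, the patch passes.

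The norm of a column of $g_1^{-1}$ is the reciprocal of the distance from a row of $g_1$ to the span of the others. That distance is the absolute value of a standard normal variable, so $\Pr(\mu>t)\le n^{3/2}/t$. We have $\E\norm{g_j}_F^2\le n(nD)^j/j!$, so $\E\beta\le C(nD)^2$. Lemma \ref{lem:rho} gives $\E\Xi\le Cn$. Markov's inequality now gives $\Pr(E_X)\le C(nD)^2/t$, a bound that is trivial if $nD>t$.
\end{proof}

The bound $[\Psi]$ may exceed $\norm\Psi$ by a very large constant factor. The connectivity test succeeds nevertheless, because $\Phi$ is a normalized trace of an $n\times n$ random matrix and is almost constant on the sphere.

\begin{thm}\label{thm:pass}
Assume (\ref{eq:default}). The constants $K,L,\tau,n_0$ can be chosen so that the connectivity test fails with probability at most $C_\theta(s_0/9)^{2n}$.
\end{thm}

\begin{proof}
Lemma \ref{lem:norm}(c), with $\sigma^2=d!$, gives $\norm{[F_{(d)}]}_{L^{2n}}\le K_0\sqrt n$ for all $d\le D_0$, where $K_0\ge1$ depends only on $\theta$. Take $K=9K_0/s_0$. By Markov's inequality, (\ref{eq:testa}) fails with probability at most $D_0(s_0/9)^{2n}$. This choice fixes $\Lambda$. Now take $L$ so large that
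\[
2\tau:=\frac{3\delta^3}{16}\left(1-\frac{\delta^2}{4\Lambda}\right)^L-\Lambda\left(1-\frac{\delta^2}{\Lambda}\right)^L>0 .
\]

Fix $p\in S^n$, and let $g$ be the expansion of $F$ at $p$. In the basis $U$ we have $W=g_1^Tg_1/n$ and $A=(2/n)\langle g_0,g_2\rangle$. Put $\psi(\lambda)=\max\{1-\lambda/\Lambda,0\}^L(\lambda-\delta^2)$. If (\ref{eq:testa}) holds, then $\norm W\le\Lambda$, $|g_0|^2\le\Lambda n$, and
\[
\Phi(p)=\Phi_1+\Phi_2,\qquad \Phi_1=\frac1n\tr\psi(g_1^Tg_1/n),\qquad\Phi_2=\frac1n\tr(PA).
\]
The mean $\phi=\E\Phi_1$ does not depend on $p$.

We first show that $\phi\le-2\tau$ for large $n$. Completing $g_1$ to a square Gaussian matrix can only increase the eigenvalues of $g_1^Tg_1/n$. For the square matrix, the Marchenko--Pastur law \cite{mp} says that the expected fraction of eigenvalues in $[0,\delta^2/4]$ tends to
\[
\frac1{2\pi}\int_0^{\delta^2/4}\sqrt{(4-\lambda)/\lambda}\,d\lambda\ge\frac{\sqrt3\,\delta}{2\pi}>\frac\delta4 .
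\]
On that interval $\psi\le-\frac34\delta^2(1-\delta^2/(4\Lambda))^L$. On all of $[0,\infty)$ we have $\psi\le\Lambda(1-\delta^2/\Lambda)^L$. So $\phi\le-2\tau$ once $n$ exceeds a bound that depends only on $\theta$. Choose $n_0$ larger than this bound and than $2\Lambda/\tau$. We may assume $n\ge n_0$, since smaller $n$ are covered by the constant $C_\theta$.

Next we show concentration. The function $\sigma\mapsto\psi(\sigma^2)$ is $C_\theta$-Lipschitz. The vector of singular values of a matrix is a $1$-Lipschitz function of the matrix in the Frobenius norm. Hence $\Phi_1$ is a $(C_\theta/n)$-Lipschitz function of $g_1$, and Gaussian concentration \cite{agz} gives $\Pr(|\Phi_1-\phi|>t)\le2e^{-c_\theta t^2n^2}$. Now condition on values of $g_0$ and $g_1$ with $\norm W\le\Lambda$ and $|g_0|^2\le\Lambda n$. Then $\Phi_2$ is a linear function of $g_2$. It is a centered Gaussian variable of variance at most
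\[
\frac4{n^4}\,|g_0|^2\,\frac{D_0}{2}\norm P_F^2\le\frac{2\Lambda D_0}{n^2}.
\]
Therefore, for each fixed $p$ and each $t>0$,
\begin{equation}\label{eq:conc}
\Pr\big(\text{(\ref{eq:testa}) holds and }|\Phi(p)-\phi|>t\big)\le4e^{-c_\theta t^2n^2}.
\end{equation}

Finally, the polarization formula is
\[
\Psi(v_1,\ldots,v_J)=\frac1{2^JJ!}\sum_{\epsilon\in\{\pm1\}^J}\epsilon_1\cdots\epsilon_J\,\Psi\Big(\sum_a\epsilon_av_a\Big).
\]
With Lemma \ref{lem:norm}(b) it shows that $[\Psi]\le K_1\max_{p\in\mathcal P}|\Phi(p)-\Phi(e_0)|$. Here $K_1=(2J/\theta)^{J/2}(2J)^J$, and $\mathcal P$ is a nonrandom set of at most $2^{\nu+2J}$ unit vectors. Apply (\ref{eq:conc}) with $t=\tau/(1+2K_1)$ to $e_0$ and to each point of $\mathcal P$. Except with probability $C_\theta2^ne^{-c_\theta n^2}$, condition (\ref{eq:testa}) implies
\[
\Phi(e_0)+[\Psi]\le-2\tau+t+2K_1t=-\tau .
\]
The exceptional probability is at most $C_\theta(s_0/9)^{2n}$.
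\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. For every $\varepsilon>0$ there are $\theta$ and $C_\varepsilon$ such that, for all $n\ge1$ and all degrees $d_1,\ldots,d_n\ge2$, Algorithm TS finds all real zeros of a Kostlan system at expected cost at most
\[
C_\varepsilon\,D^C\,N\,\Bez^{1/2+\varepsilon}.
\]
\end{thm}

\begin{proof}
Correctness is Theorem \ref{thm:correct}. If $i>m_\ell$, then $d_i>D_0$ and $1/s_\ell<\sqrt{d_i}/\theta^3$. By the choice of $D_0$,
\[
\frac{9}{\theta s_\ell}\le\frac{9}{\theta^4}\sqrt{d_i}\le d_i^{1/2+\theta}.
\]
So at every level the bound of Theorem \ref{thm:count} is at most $Z\varpi^{1/4}$, where
\[
Z=18\,\theta^{-1}\nu^{3/2}e^{C\theta n}\Bez^{1/2+\theta}.
\]

If the connectivity test passes, Step 1 examines only surviving patches and their neighbors. If it fails, Step 1 examines at most $(9/s_0)^{2n}$ patches. Theorem \ref{thm:count} with $\varpi=1$ and Theorem \ref{thm:pass} give
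\[
\E R_0\le(2\nu+1)Z+C_\theta .
\]

Let $Q_\ell$ be the number of patches of level $\ell$ that survive and fail the Kantorovich test. Then $R_{\ell+1}\le2Q_\ell$. We claim that
\[
\E Q_\ell\le C_\theta Z\,(nD)^{1/2}s_\ell^{1/16}.
\]
If $m_\ell=n$, this follows from Theorem \ref{thm:count} and Lemma \ref{lem:kfail}. If $m_\ell<n$, then $s_\ell>\theta^3/\sqrt D$, and it follows from Theorem \ref{thm:count} with $\varpi=1$. Since $\sum_\ell(\ell+2)s_\ell^{1/16}\le C\nu^2$, we obtain
\[
\E\sum_\ell(\ell+1)R_\ell\le C_\theta(nD)^CZ .
\]

The degree of $\Phi$ depends only on $\theta$. So by Lemma \ref{lem:norm}(b), the connectivity test costs at most $C_\theta n^{C_\theta}M_\theta$. By Lemmas \ref{lem:morse} and \ref{lem:sound}, the descent costs at most $C_\theta(nD)^CN$. With Lemma \ref{lem:cost}, the total expected cost is at most
\[
C_\theta\,n^{C_\theta}\,(1400/\theta)^{\theta\nu}e^{C\theta n}\,D^CN\,\Bez^{1/2+\theta}.
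\]
Choose $\theta\le\varepsilon/3$ so small that $(1400/\theta)^{2\theta}e^{C\theta}\le2^{\varepsilon/3}$. We have $n^{C_\theta}\le C_\varepsilon2^{\varepsilon n/3}$ and $2^n\le\Bez$, so the theorem follows.
\end{proof}

The expected number of zeros on $S^n$ is $2\sqrt{\Bez}$ \cite{shubsmale}, and this is a lower bound on the expected cost of any algorithm that lists them. As $n\to\infty$, the factor $D^CN$ is $\Bez^{o(1)}$ if $D=o(n)$, and also if all degrees are equal and at most $n^{1+o(1)}$. In these ranges the least possible exponent of $\Bez$ in the average cost is therefore exactly $1/2$.

Our last theorem bounds the overhead when completeness need not be certified. Its proof extends the curvature argument of Montanari and Subag \cite{ms} from one direction to two.

\begin{thm}\label{thm:fast}
There is a deterministic algorithm whose output consists of fast starting points with distinct associated zeros, and which has the following properties on a Kostlan system. It finds all zeros on $S^n$ with probability at least $1-e^{-n}$, and its expected cost is at most
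\[
N\sqrt{\Bez}\,\exp\big(C\sqrt n\,\log^{3/2}(nD)\big).
\]
\end{thm}

\begin{proof}
Let $r=\lceil C_1\sqrt{n\log(nD)}\,\rceil$, where $C_1$ is a large absolute constant. Replace (\ref{eq:default}) by
\[
\theta=\frac1{20n},\qquad s_0=\frac{\theta^3}{\sqrt D},\qquad m_0=\max\{n-r,0\},\qquad m_\ell=n\quad(\ell\ge1).
\]
Then (\ref{eq:admissible}) holds. Put $a=(nD)^5$, $\gamma=\delta/(4n)$ and $\Gamma=11a^2$. Omit the connectivity test, and run the descent for at most $12(\Gamma/\gamma)^3$ steps. If it reaches $\Omega$, carry out the search and Steps 2 and 3. Otherwise return the empty list.

The numbers $1/\theta$, $1/s_0$, $M_\theta$, $e^{C\theta n}$ and $\Gamma/\gamma$ are at most $(nD)^C$. By Theorem \ref{thm:count}, the expected number of survivors at level $0$ is at most $(nD)^{Cr}\sqrt{\Bez}$. For $\ell\ge1$, Theorem \ref{thm:count} and Lemma \ref{lem:kfail} give $\E Q_\ell\le(nD)^C\sqrt{\Bez}\,s_\ell^{1/16}$. Lemma \ref{lem:cost} now gives the bound on the cost.

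By the proof of Theorem \ref{thm:correct}, the list is complete if $F$ has the $(\gamma,\Gamma)$ saddle property. This is trivial if $m_0=0$. So assume $n>r$; in particular $n$ and $r$ are large.

By Banach's theorem \cite{banach}, the norm of a symmetric multilinear form equals the maximum modulus of its polynomial on the sphere. Hence $\norm{f_i}$ is at most twice the maximum of $|f_i|$ on a $1/(2D)$-net, which can be taken to have at most $(5D)^\nu$ points. A Gaussian tail bound shows that $\norm{f_i}\le2nD$ for all $i$, except with probability $e^{-2n}$. Then $F$ and its first three derivatives have norm at most $a$ on $B^\nu$, which gives (ii).

Fix $p\in S^n$ and a unit vector $u\in\R^{m_0}$. The space $p^\perp\cap\ker F'(p)$ almost surely has dimension $r$, and it depends only on $g_1$. Given $g_1$, the form $\langle u,F''(p)(v,v)\rangle$ on this space has matrix $(\sum_iu_i^2(d_i-1))^{1/2}\,G$. Here $G$ is an $r\times r$ matrix from the Gaussian orthogonal ensemble with off-diagonal variance $1$, and the scalar factor is at least $1$.

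Let $\varphi$ be continuous, equal to $1$ on $(-\infty,-1]$, equal to $0$ on $[-1/2,\infty)$, and linear in between. The variable $\tr\varphi(G/\sqrt r)$ has mean at least $cr$ by the semicircle law, and it is a $C$-Lipschitz function of the entries of $G$ \cite{agz}. So it is at least $2$, except with probability $e^{-cr^2}$. In that case there is a two-dimensional subspace of $p^\perp\cap\ker F'(p)$ whose unit vectors satisfy $\langle u,F''(p)(v,v)\rangle\le-1$.

Let $\xi=\delta/(8a)\ge(nD)^{-C}$, and let $p$ and $u$ range over $\xi$-nets. There are at most $(3/\xi)^{2\nu}$ pairs. If $C_1$ is large enough, all of them have such a subspace, except with probability $e^{-2n}$.

Now let $x\notin\Omega$. Choose $p$ and $u$ in the nets within $\xi$ of $x$ and of $F(x)/|F(x)|$. Move the subspace by a rotation $O$ with $Op=x$ and $\norm{O-I}\le\xi$. Every unit vector $v$ in the image satisfies $v\perp x$,
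\[
|F'(x)v|\le2a\xi,\qquad \langle F(x),F''(x)(v,v)\rangle\le(-1+4a\xi)|F(x)|\le-\delta/2 .
\]
By (\ref{eq:hess}), $n\Hess H(x)(v,v)\le\delta^2/16-\delta/2<-\delta/4$. This gives (i). The total probability of failure is at most $2e^{-2n}\le e^{-n}$.
\end{proof}

\section{Conclusion and future directions}

All real zeros of a Kostlan system can be listed and certified at an average cost governed by $\sqrt{\Bez}$, the number of real zeros, instead of $\Bez$. The result is a complexity theorem. The constants in (\ref{eq:default}) and in the connectivity test are very large, and we have not implemented the algorithm. The following questions are not settled here.
\begin{itemize}
\item \textbf{The price of certification}. Can completeness be certified within the smaller overhead of Theorem \ref{thm:fast}? Can either overhead be made polynomial?
\item \textbf{Few variables and high degree}. For fixed $n$, the factor $D^CN$ paid at each patch is the dominant loss. Passing truncated expansions from a patch to its halves might reduce it.
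\item \textbf{Finite precision}. The tests have slack, and the work on a patch involves only the input and that patch. We have not carried out an analysis of rounding errors.
\item \textbf{Other distributions}. Theorem \ref{thm:correct} needs no randomness, but the count of patches uses the independence of the value and the derivatives. It would be useful to know which other models, such as random coefficients in the Bernstein basis, admit an algorithm whose cost matches the number of real zeros.
\end{itemize}

\end{document}
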